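\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Fourier restriction to smooth convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every smooth convex surface in $\R^3$ and every $p$, we determine the infimum of the exponents $q$ for which the Fourier extension operator maps $L^p$ into $L^q$. No assumption is made on where, or to what order, the curvature vanishes. The answer is an integrability condition on the areas of caps. With affine surface measure, we prove that every such surface obeys the estimates of the sphere for $q>\max\{3,2p'\}$. We also reach the whole scaling line $q=2p'>3$ for surfaces of finite type, and uniformly for graphs of convex polynomials of bounded degree. These results are deduced from the recent restriction theorem for the paraboloid.
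\end{abstract}

\maketitle

\section{Introduction}

The work of Buschenhenke--M\"uller--Vargas \cite{BMV} and Schwend--Stovall \cite{SS} on the surfaces
\begin{equation}\label{E:model}
\{(|\xi_1|^{\beta_1}+|\xi_2|^{\beta_2},\xi):\xi\in Q\},\qquad Q:=[-1,1]^2,
\end{equation}
shows that vanishing curvature affects the restriction problem in ways that the $L^2$ theory does not detect. These surfaces are accessible because they split into pieces that, after rescaling, are elliptic above rectangles. On a general surface the curvature may be small on thin curved sets, and the direction in which it is small may turn.

In this article we treat all smooth convex surfaces in $\R^3$. Thus $\Sigma$ will be the $C^\infty$ boundary of a compact convex body, with surface measure $\sigma$ and Gaussian curvature $\kappa\geq0$. For a graph we write
$$
\E_gf(t,x):=\int e^{i(tg(\xi)+x\cdot\xi)}f(\xi)\,d\xi,\qquad (t,x)\in\R^{1+2}.
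$$
Our positive results rest on the following theorem from a recent preprint of OpenAI, which we use as a black box. Its second assertion is derived there from the first by means of \cite{LRS}.

\begin{theorem}[\cite{OAI}]\label{T:parab}
Let $3<p<\infty$. If $g(\xi)=|\xi|^2$ and $f$ is supported in a fixed ball, then $\|\E_gf\|_p\lesssim\|f\|_p$. Moreover, $\|e^{it\Delta}f\|_{L^p([0,1]\times\R^2)}\lesssim\|f\|_{W^{s,p}(\R^2)}$ for $s>2-\frac6p$.
\end{theorem}

The geometry of $\Sigma$ will enter only through the areas of the caps of Bruna--Nagel--Wainger \cite{BNW},
$$
V(x,\delta):=\sigma\{y\in\Sigma:\dist(y,T_x\Sigma)\leq\delta\},
$$
where $T_x\Sigma$ is the affine tangent plane.

\begin{definition}
Let $1\leq p,q\leq\infty$ and $\frac1r:=(\frac1q-\frac1p)_+$. We say that $\Sigma$ satisfies the \emph{cap condition} at $(p,q)$ if
\begin{equation}\label{E:cap}
\sup_{0<\delta\leq1}\delta^{-\frac1q}\bigl\|V(\cdot,\delta)^{\frac1{p'}-\frac1q-\frac1r}\bigr\|_{L^r(\sigma)}<\infty.
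\end{equation}
\end{definition}

For $q\geq p$ this is the condition imposed by a single Knapp example. For $q<p$ the power of $V$ is $1-\frac2q$, and the condition comes from sums of Knapp examples. Our first main result says that there is no other obstruction, except possibly at the critical exponent.

\begin{theorem}\label{T:surface}
If $\Sigma$ satisfies the cap condition at $(p,q)$, then $f\mapsto\widehat{f\sigma}$ is bounded from $L^p(\sigma)$ to $L^{\tilde q}(\R^3)$ for every $\tilde q>q$.
\end{theorem}

\begin{proposition}\label{P:neg}
If $f\mapsto\widehat{f\sigma}$ is bounded from $L^p(\sigma)$ to $L^q(\R^3)$, then $\Sigma$ satisfies the cap condition at $(p,q)$.
\end{proposition}

For example, the critical exponent for bounded data is the infimum of those $q$ for which $\int_\Sigma V(x,\delta)^{q-2}\,d\sigma(x)\lesssim\delta$. For \eqref{E:model} with even $\beta_j$, the cap condition gives back the region of \cite{BMV,SS}, up to its boundary. For a new example, let $\Sigma$ be positively curved except at one point, near which it is the graph of $\xi_2^2+\xi_1^m+\xi_1^2\xi_2^n$, with $m\geq4$ and $n\geq2$ even. There $V\sim\delta(\delta^{1-2/m}+|\xi_1|^{m-2}+|\xi_2|^n)^{-1/2}$, and the critical exponent for bounded data is
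$$
\max\Bigl\{3,\ \frac{4m+2}{m+2}-\frac{2(m-2)}{n(m+2)}\Bigr\}.
$$
This depends on $n$, although the Newton polyhedron does not.

We turn next to the affine surface measure $d\mu:=\kappa^{1/4}d\sigma$. Sj\"olin \cite{Sj} proved that a convex plane curve with affine arclength obeys the restriction estimates of the circle. The analogue for surfaces is known as the affine restriction problem; see \cite{CZ}.

\begin{theorem}\label{T:affine}
For every smooth convex surface $\Sigma$,
\begin{equation}\label{E:affine}
\|\widehat{f\mu}\|_{L^q(\R^3)}\lesssim\|f\|_{L^p(\mu)}
\end{equation}
whenever $q>3$ and $q>2p'$.
\end{theorem}

Recall that $\Sigma$ is of \emph{finite type} if no tangent line has contact of infinite order. Equivalently, $\dist(y,T_x\Sigma)\gtrsim|x-y|^m$ on $\Sigma$ for some $m$. This holds whenever $\Sigma$ is real analytic.

\begin{theorem}\label{T:line}
\emph{(i)} If $\Sigma$ is of finite type, then \eqref{E:affine} holds if and only if $q>3$ and $q\geq2p'$.

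\emph{(ii)} Let $g$ be a convex polynomial on $\R^2$ of degree at most $D$. Then \eqref{E:affine} holds for the entire graph of $g$ whenever $q=2p'>3$, with a constant depending only on $D$ and $q$.
\end{theorem}

The necessity in (i) is classical, since $\kappa>0$ somewhere.

Most earlier work on general degenerate surfaces concerns $p=2$. For surface measure, that theory is due to Ikromov--M\"uller \cite{IM}, and does not require convexity. For affine surface measure, $L^2$ estimates were obtained by Oberlin \cite{Ob} under a multiplicity hypothesis, by Carbery--Kenig--Ziesler \cite{CKZ} and Palle \cite{Pal} for homogeneous and mixed homogeneous polynomials, by Li \cite{Li} for smooth surfaces with an $\eps$ loss, and by Lee--Oh \cite{LO} for analytic convex surfaces of finite type. Beyond the Stein--Tomas range, the results known to us require special structure, such as additivity \cite{BMV,SS} or rotational symmetry \cite{Sto}. Jin \cite{Jin} has studied the hyperbolic counterpart of \cite{SS}. The strategy of deducing degenerate estimates from elliptic ones is that of \cite{Sto,SS}.

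The main new step is in Section~\ref{S:cells}. We reduce to thin curved cells on which one principal curvature is about $1$ and the other is about $\lambda$. The Gauss image of a cell lies within $O(\lambda)$ of a curve. Because $\kappa\geq0$, the slope of that curve determines the degenerate direction to within $O(\lambda^{1/2})$. At scales on which the curve bends, a trilinear estimate is strong enough. At the remaining scales the Hessians are mutually comparable, and we compare with the paraboloid. A sharp $L^4$ estimate on each cell then gives all other exponents by interpolation. The tools in Section~\ref{S:tools} adapt known arguments, which are credited there.

Several questions remain open. We do not decide when $\tilde q=q$ is allowed in Theorem~\ref{T:surface}; for the sphere it is allowed if $p<3$ and not if $p\geq3$. Nor do we reach the scaling line without the finite type hypothesis, or obtain a constant in \eqref{E:affine} that is uniform over all convex surfaces, as Sj\"olin's is over curves. The analysis of cells is special to $\R^3$.

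\subsection*{Notation}
We set $J=J_g:=\det D^2g$, so that $d\mu=J^{1/4}d\xi$ on a graph, and $\Pi_R:=[-R,R]\times\R^2$. An estimate containing $\eps$ is asserted for every $\eps>0$, and we relabel $\eps$ freely. Implicit constants may depend on $\eps$, on the exponents, and on the surface or bounded family of phases under discussion. A semialgebraic set has \emph{bounded complexity} if it is described by $O(1)$ polynomials of degree $O(1)$. We use without comment that bounded operators between Lebesgue spaces extend to $\ell^2$-valued functions.

\section{Square functions, transversality, sparse balls, and Macbeath regions}\label{S:tools}

The lemmas in this section do not depend on how the curvature vanishes.

\subsection{Square functions}

We begin with the reverse square function estimate for the paraboloid. It is contained in the estimate for the cone in $\R^4$ obtained by Temur \cite{Tem}, who also uses local smoothing to pass from a spatial bound to a space-time bound. We include a proof from Theorem~\ref{T:parab}.

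\begin{lemma}\label{L:SF}
Let $\Lambda\geq2$. For $a$ in a finite set and $\theta\in\Z^2\cap B(0,\Lambda)$, let $G_{a,\theta}\in L^3(\R^3)$ have Fourier support in $\{(s,\xi):|\xi-\theta|\lesssim1,\ |s-|\xi|^2|\lesssim1\}$. Then
$$
\Bigl\|\Bigl(\sum_a\bigl|\sum_\theta G_{a,\theta}\bigr|^2\Bigr)^{\frac12}\Bigr\|_3\lesssim\Lambda^\eps\Bigl\|\Bigl(\sum_{a,\theta}|G_{a,\theta}|^2\Bigr)^{\frac12}\Bigr\|_3.
$$
\end{lemma}

\begin{proof}
Let $U(t)$ have symbol $e^{it|\xi|^2}$. Interpolating Theorem~\ref{T:parab} with the conservation of the $L^2$ norm and rescaling,
\begin{equation}\label{E:LS}
\int_{-T}^T\|U(t)f\|_3^3\,dt\lesssim(\Lambda T)^\eps T\|f\|_3^3,\qquad T\geq1,
\end{equation}
for $f$ with frequencies $O(\Lambda)$. Let $\|f\|_{(p)}$ be the $\ell^p$ norm, over the unit lattice squares, of the $L^2$ norms of $f$ on those squares. If $h_\theta$ has frequencies within $O(1)$ of $\theta$, local orthogonality gives
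\begin{equation}\label{E:orth}
\bigl\|\sum h_\theta\bigr\|_{(p)}\lesssim\bigl\|(\sum|h_\theta|^2)^{\frac12}\bigr\|_p,\qquad2\leq p\leq\infty.
\end{equation}
Let $S(\Lambda)$ be the best constant in
$$
\|Uf\|_{L^3([0,1]\times\R^2)}\leq S(\Lambda)\|f\|_{(\infty)}^{1/3}\|f\|_2^{2/3}
$$
for $f$ with frequencies in $B(0,\Lambda)$. By \eqref{E:LS} and Bernstein's inequality, $S(\Lambda)\lesssim\Lambda$. We claim that $S(\Lambda)\lesssim\Lambda^\eps$.

Let $\|f\|_{(\infty)}=1$ and $m:=\|f\|_2^2$. Expand $f=\sum_Tc_T\phi_T$ in a tight frame $\phi_T(x)=e^{i\theta\cdot x}\phi(x-k)$, where $T=(k,\theta)\in\Z^2\times\Z^2$ and $\widehat\phi\in C_c^\infty(Q)$. Then $\sum|c_T|^2\lesssim m$ and $\sup_k\sum_\theta|c_{k,\theta}|^2\lesssim1$. For $|t|\leq1$, the packet $u_T:=U\phi_T$ decays rapidly in $|x-k+2t\theta|$. Set $u:=Uf$, $u_\theta:=\sum_kc_Tu_T$, and
$$
\rho(t,x):=\sum_T|c_T|^2\jp{x-k+2t\theta}^{-10}.
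$$
Then $\sum_\theta|u_\theta|^2\lesssim\rho\lesssim\Lambda^2$ and $\rho(t,x)\lesssim\jp{x-y}^{10}\rho(t,y)$. For every $\eta>0$,
\begin{equation}\label{E:two}
\int_0^1\!\!\int\Bigl(\rho^{3/2}+\frac{|u|^4}{1+\rho}\Bigr)\,dx\,dt\lesssim\Lambda^\eta m.
\end{equation}
Indeed, $\rho\lesssim\jp{\cdot}^{-10}*\sum|c_Tu_T|^2$, so the first term is bounded by applying \eqref{E:LS} to the $\ell^2$-valued function $(c_T\phi_T)_T$.

For the second term we use refined decoupling \cite[Theorem 4.2]{GIOW}, which after rescaling and summation over balls reads as follows. Suppose that $|c_T|\sim\alpha$ for $T\in\mathbb T$. Let $Y\subseteq[0,1]\times\R^2$ be a union of $\Lambda^{-1}\times1\times1$ boxes, each meeting at most $N$ of the tubes $\{|x-k+2t\theta|\leq\Lambda^\eta\}$, $T\in\mathbb T$. Then $\int_Y|\sum_{\mathbb T}c_Tu_T|^4\lesssim\Lambda^\eta N\alpha^4\#\mathbb T$. On the boxes meeting $\{\rho\leq M\}$ we may take $N\lesssim\Lambda^{10\eta}M\alpha^{-2}$, and the bound becomes $\Lambda^{11\eta}Mm$. We sum over dyadic $\alpha\geq\Lambda^{-2}$ and $1\leq M\lesssim\Lambda^2$. The coefficients smaller than $\Lambda^{-2}$ contribute a function which is $O(1)$ and has squared $L^2$ norm $O(m)$. This proves \eqref{E:two}.

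Fix $t_0\in[0,1]$ at which the inner integral in \eqref{E:two} is $O(\Lambda^\eta m)$. Let $M:=\Lambda^{8\eta}$ and $\chi:=\psi*1_{\{\rho(t_0,\cdot)>M\}}$, where $\int\psi=1$ and $\widehat\psi\in C_c^\infty(B(0,1))$. The slow variation of $\rho=\rho(t_0,\cdot)$ gives
$$
|\chi|\lesssim\min\{1,\rho/M\},\qquad|1-\chi|\lesssim\min\{1,M/(1+\rho)\}.
$$
Write $f=f_1+f_2$, where $U(t_0)f_2=\chi u(t_0)$. Then $\|U(t_0)f_1\|_4^4\lesssim M\Lambda^\eta m$ and $\|f_1\|_2^2\lesssim m$. By H\"older's inequality and \eqref{E:LS}, $\|Uf_1\|_{L^3([0,1]\times\R^2)}^3\lesssim\Lambda^{6\eta}m$. Next,
$$
\|f_2\|_2^2\lesssim\sum_\theta\|\chi u_\theta(t_0)\|_2^2\lesssim M^{-1/2}\int\rho^{3/2}\lesssim\Lambda^{-3\eta}m.
$$
On frequencies near $\theta$, the kernel of $U(-t_0)$ decays rapidly away from $2t_0\theta$. Hence $|U(-t_0)[\chi u_\theta(t_0)](x)|^2\lesssim\sum_k|c_{k,\theta}|^2\jp{x-k}^{-10}$, and $\|f_2\|_{(\infty)}\lesssim1$ by \eqref{E:orth}. We conclude that
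$$
S(\Lambda)\lesssim\Lambda^{2\eta}+\Lambda^{-\eta}S(\Lambda+1).
$$
Iterating $\lceil1/\eta\rceil$ times proves the claim.

The claim is a restricted strong type bound, at the exponent $3$ of the scale $\|\cdot\|_{(p)}$, for $U$ composed with a smooth frequency cutoff. At the exponents $2$ and $\infty$ this operator has norm $O(\Lambda^C)$. Real interpolation on either side of $3$, followed by complex interpolation, gives $\|Uf\|_{L^3([0,1]\times\R^2)}\lesssim\Lambda^\eps\|f\|_{(3)}$. Restarting \eqref{E:LS} from a suitable time in $[0,1]$,
$$
\int_\R\jp t^{-3}\|U(t)f\|_3^3\,dt\lesssim\Lambda^\eps\|f\|_{(3)}^3.
$$

Now let $G=\sum_\theta G_\theta$ be as in the lemma, with a single index $a$. For a fixed Schwartz function $\varphi$, we have $G(t)=\int\varphi(t-t')U(t-t')G(t')\,dt'$. Therefore $\|G\|_3^3\lesssim\Lambda^\eps\int\|G(t')\|_{(3)}^3\,dt'$, and \eqref{E:orth} completes the proof in this case. The general case follows from Khintchine's inequality.
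\end{proof}

The next lemma plays the role that ellipticity above rectangles plays in \cite{SS}. Its domain is an arbitrary set. The proof is a vector-valued form of the iteration of Pramanik--Seeger \cite{PS}.

\begin{lemma}\label{L:jet}
Let $0<\eta\leq1$ and $R\geq2$. Let $E\subseteq B(0,1)$ be measurable, and suppose that for all $\xi,\xi'\in E$ we have $|\nabla g(\xi')-\nabla g(\xi)|\leq3|\xi'-\xi|$ and
\begin{equation}\label{E:jet}
\bigl|g(\xi')-g(\xi)-\nabla g(\xi)\cdot(\xi'-\xi)-|\xi'-\xi|^2\bigr|\leq R^{-\eta}|\xi'-\xi|^2.
\end{equation}
Then $\|\E_gf\|_{L^3(\Pi_R)}\leq C_{\eps,\eta}R^\eps\|f\|_3$ for $f$ supported in $E$.
\end{lemma}

\begin{proof}
We may assume that $R$ is large and, after subtracting a linear function, that $|\nabla g|\leq6$ on $E$. Let $K\sim R^{\eta/2}$ be a power of $2$. Let $n=O(1/\eta)$ be the least integer with $R':=K^{2n}\geq R$. Let $\mathcal D_j$ be the family of dyadic squares of side $K^{-j}$ that meet $E$. For such a square $\tau$, choose $\xi_\tau\in\tau\cap E$, and set
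$$
v_\tau:=\nabla g(\xi_\tau),\qquad F_\tau:=w(t/R')\E_g(f1_\tau),\qquad X_j:=\bigl\|\bigl(\textstyle\sum_{\tau\in\mathcal D_j}|F_\tau|^2\bigr)^{1/2}\bigr\|_3.
$$
Here $\widehat w\in C_c^\infty([-1,1])$ and $|w|\geq1$ on $[-1,1]$.

For $\tau\in\mathcal D_j$, $j<n$, consider the frequency translation
\begin{equation}\label{E:transl}
(s,\xi)\mapsto\bigl(s-g(\xi_\tau)+\tfrac14|v_\tau|^2,\ \xi-\xi_\tau+\tfrac12v_\tau\bigr).
\end{equation}
By \eqref{E:jet}, it moves the Fourier support of $F_\tau$ to within $O(K^{-2j-2})$ of the paraboloid. It changes neither $|F_\tau|$ nor $|F_\theta|$ for the children $\theta$ of $\tau$. After parabolic rescaling, Lemma~\ref{L:SF} with $a=\tau$ gives $X_j\lesssim R^\eps X_{j+1}$. Hence $\|\E_gf\|_{L^3(\Pi_R)}\lesssim R^{n\eps}X_n$.

For $\tau\in\mathcal D_n$, let $f_\tau$ be the translate of $f1_\tau$ given by \eqref{E:transl}. Adding \eqref{E:jet} to the same inequality with $\xi,\xi'$ exchanged shows that $|v_\tau-v_{\tau'}|\geq|\xi_\tau-\xi_{\tau'}|$. Thus the supports of the $f_\tau$ have bounded overlap. On each of them the translated phase is $|\xi|^2+O(1/R')$. On any time interval of length $R'$, we expand the exponential of the error in a power series about the center of the interval. We then apply the $\ell^2$-valued form of the $L^3$ estimate for the paraboloid on such a slab, which holds with constant $O(R^\eps)$ by Theorem~\ref{T:parab} and interpolation with $L^2$. Summing with the weight $w$,
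$$
X_n\lesssim R^\eps\bigl\|(\textstyle\sum|f_\tau|^2)^{1/2}\bigr\|_3\lesssim R^\eps\|f\|_3.\qedhere
$$
\end{proof}

\subsection{Transversality}

We need the trilinear theorem of Bennett--Carbery--Tao \cite{BCT} with no bound on second derivatives. The inductions of \cite{Guth,Bej} provide this.

\begin{lemma}\label{L:tri}
Let $g$ be convex and $C^1$ on a convex set containing $E_1,E_2,E_3\subseteq B(0,\Lambda)$, where $\Lambda\geq1$. Suppose that $|\nabla g|\leq1$ on the $E_j$, and that any three points $v_j\in\nabla g(E_j)$ span a triangle of area at least $a>0$. Then, for $R\geq1$ and $f_j$ supported in $E_j$,
$$
\int_{\Pi_R}\prod_{j=1}^3|\E_gf_j|\leq C_{\eps,a}(\Lambda R)^\eps\prod_{j=1}^3\|f_j\|_2.
$$
\end{lemma}

\begin{proof}
Let $K$ be large in terms of $\eps$ and $a$. Cutting each $E_j$ into $O(K^2)$ pieces, we may assume that $\nabla g(E_j)\subseteq B(v_j,1/K)$ with $v_j\in\nabla g(E_j)$. By convexity,
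\begin{equation}\label{E:lip}
|g(\xi')-g(\xi)-v_j\cdot(\xi'-\xi)|\leq|\xi'-\xi|/K,\qquad\xi,\xi'\in E_j.
\end{equation}
Let $A(r)$ be the best constant in $\int\prod|F_j|\leq A(r)r^{-3/2}\prod\|F_j\|_2$ for $F_j$ with Fourier support within $1/r$ of the graph above $E_j$. Bernstein's inequality gives $A(1/\Lambda)\lesssim1$.

Suppose that the Fourier supports lie within $1/(Kr)$ of the graphs. Write $F_j=\sum_\theta F_{j,\theta}$ according to a partition of the $\xi$ plane into squares of side $1/r$. By \eqref{E:lip}, the quantity $s-v_j\cdot\xi$ varies by $O(1/(Kr))$ on the Fourier support of $F_{j,\theta}$. Hence $\sum_\theta|F_{j,\theta}(t,x)|^2\lesssim(Kr)^{-1}H_j(x+tv_j)$, where
$$
H_j(y):=r^{-2}\int\jp{(y-x-tv_j)/r}^{-10}\sum_\theta|F_{j,\theta}(t,x)|^2\,dt\,dx,\qquad\|H_j\|_1\lesssim\|F_j\|_2^2.
$$
Tile $\R^3$ by cubes $\Delta$ of side $r$. Let $\psi_\Delta$ be a Schwartz function adapted to $\Delta$, with $|\psi_\Delta|\geq1$ on $\Delta$ and Fourier support in $B(0,\frac1{2r})$. By orthogonality, $\|\psi_\Delta F_j\|_2^2\lesssim r^3(Kr)^{-1}\inf_\Delta H_j(x+tv_j)$. Therefore
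$$
\int\prod|F_j|\leq A(r)r^{-\frac32}\sum_\Delta\prod\|\psi_\Delta F_j\|_2\lesssim A(r)(Kr)^{-\frac32}\int\prod H_j(x+tv_j)^{\frac12}.
$$
The Loomis--Whitney inequality gives $A(Kr)\leq Ca^{-1/2}A(r)$ with $C$ absolute. This is at most $K^\eps A(r)$. We iterate until $r\geq R$, and take $F_j=w(t/r)\E_gf_j$ with $w$ as above.
\end{proof}

\subsection{Sparse balls}

The following is a quantitative form of Tao's $\eps$-removal lemma \cite{Tao}; compare the appendix of \cite{BG}.

\begin{lemma}\label{L:eps}
Let $g$ lie in a bounded subset of $C^\infty(2Q)$, and fix $m\geq2$, $2\leq p\leq\infty$, and $2\leq q<\tilde q<\infty$. Let $U\subseteq\frac12Q$ and $0<\lambda\leq\frac12$. Assume that for each $\xi\in U$ there are $2\leq k\leq m$ and a unit vector $e$ with $|\partial_e^kg|\geq\lambda$ on $B(\xi,\lambda)$. Assume also that
$$
\|\E_gf\|_{L^q(B(0,R))}\lesssim R^\eps B\|f\|_p,\qquad R\geq2,
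$$
for $f$ supported within $\lambda$ of $U$. Then $\|\E_gf\|_{\tilde q}\lesssim\lambda^{-\eps}B^{q/\tilde q}\|f\|_p$ for $f$ supported in $U$.
\end{lemma}

\begin{proof}
Let $\Delta$ be a square of side at most $\lambda/2$ meeting $U$. Van der Corput's lemma gives $|\E_g1_\Delta(z)|\lesssim\lambda^{-1}|z|^{-1/m}$. So if $z_1,\dots,z_N$ are separated by $(CN/(\lambda|\Delta|))^m$, Schur's test for the Gram matrix gives
\begin{equation}\label{E:Bessel}
\sum_i|\E_g(f1_\Delta)(z_i)|^2\leq2|\Delta|\int_\Delta|f|^2.
\end{equation}
Let $\|f\|_p=1$, $0<\alpha\lesssim1$, and $\Omega:=\{|\E_gf|>\alpha\}$. With $C$ large, put $N:=\lceil C\alpha^{-2}\rceil$, $R_0:=(C/(\lambda\alpha))^C$, and $R_{j+1}:=R_j^C$. Summing \eqref{E:Bessel} over squares of side $\lambda/2$ shows that $\Omega$ does not contain $N$ points separated by $R_0$. Thus $\Omega$ lies within $R_0$ of a set $X$ with $\#X\leq N$.

Fix a large integer $n$. Place $x\in X$ in $X_j$ if $j\in\{1,\dots,n\}$ is least such that $\#(X\cap B(x,R_j))\leq N^{j/n}$. Then $\#(X\cap B(x,R_{j-1}))\geq N^{(j-1)/n}$. In a maximal $2R_{j-1}$-separated subset of $X_j$, each point therefore has at most $N^{1/n}$ points within distance $R_j/2$. By greedy coloring, $\Omega$ is covered by $O(nN^{1/n})$ families of balls $B(z_i,R)$. In each family $R=3R_{j-1}$ for some $j$, and the centers are $R_j/2$-separated.

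Fix a family. Let $\Delta$ range over a grid of squares of side $R^{-3}$, and set $f_i:=\sum_\Delta|\Delta|^{-1}\E_g(f1_\Delta)(z_i)1_\Delta$. For $|z|\leq R$, the difference $|\E_gf(z_i+z)-\E_gf_i(z)|$ is $O(R^{-2})$, and so at most $\alpha/2$. By \eqref{E:Bessel}, $\|(\sum|f_i|^2)^{1/2}\|_p\lesssim1$. Since $q\geq2$,
$$
\alpha^q\sum_i|\Omega\cap B(z_i,R)|\lesssim\bigl\|(\textstyle\sum_i|\E_gf_i|^2)^{1/2}\bigr\|_{L^q(B(0,R))}^q\lesssim R^{\eps'}B^q
$$
for every $\eps'>0$. Taking $n$ large and then $\eps'$ small gives $|\Omega|\lesssim(\lambda\alpha)^{-\eps}B^q\alpha^{-q}$. Integration in $\alpha$ completes the proof.
\end{proof}

\subsection{Macbeath regions}

For a closed convex set $\K\subseteq\R^3$ and $y\in\K$, let $M_y:=(\K-y)\cap(y-\K)$. The following facts are standard; see \cite{ELR}.

\begin{lemma}\label{L:Mac}
Let $y'\in\K\cap(y+tM_y)$. Then $M_{y'}\subseteq(1+t)M_y$, and if $t<1$, then $(1-t)M_y\subseteq M_{y'}$. Consequently, if $y+\frac15M_y$ meets $y'+\frac15M_{y'}$, then $M_y\subseteq\frac32M_{y'}$ and $y\in y'+\frac12M_{y'}$.
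\end{lemma}

\begin{proof}
The point $y'':=y-(y'-y)/t$ lies in $\K$. For $b\in M_{y'}$, we have $y\pm\frac b{1+t}=\frac{y'\pm b+ty''}{1+t}\in\K$. The second inclusion holds because $y'\pm(1-t)M_y\subseteq y+M_y$. For the last assertion, apply both inclusions at a common point.
\end{proof}

\section{Negative results: The proof of Proposition~\ref{P:neg}}

We may assume that $q<\infty$ and that $\delta$ is small. Let $\K$ be the body bounded by $\Sigma$. Foliating a neighborhood of $\Sigma$ by its dilates and applying the inequalities of Minkowski and H\"older, we obtain
\begin{equation}\label{E:thick}
\|\widehat F\|_q\lesssim\delta^{1/p'}\|F\|_p
\end{equation}
for $F$ supported within $2\delta$ of $\Sigma$.

For $x\in\Sigma$, let $C_x:=\{y\in\K:\dist(y,T_x\Sigma)\leq\delta\}$. A ball of fixed radius rolls freely inside $\K$, so the normals on $\Sigma\cap C_x$ differ by $O(\delta^{1/2})$. Hence $C_x$ has volume comparable to $\delta V(x,\delta)$ and surface area comparable to $V(x,\delta)$. Let $y=y(x)$ be its centroid. Then $C_x-y\subseteq3(y-C_x)$, and $y+M_y$ lies within $2\delta$ of $T_x\Sigma$. Therefore
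$$
C_x\subseteq y+3M_y,\qquad y+M_y\subseteq x+2(C_x-x).
$$

Choose a maximal family of points $x_i$ for which the sets $S_i:=y_i+\frac15M_{y_i}$ are disjoint, where $y_i=y(x_i)$. With $V_i:=V(x_i,\delta)$, we have $|S_i|\sim\delta V_i$. By Lemma~\ref{L:Mac}, for every $x\in\Sigma$ there is an $i$ such that $V(x,\delta)\sim V_i$ and $x\in y_i+5M_{y_i}$. Surface area is monotone on convex sets, so $\sigma(y_i+5M_{y_i})\lesssim V_i$. It follows that
\begin{equation}\label{E:discrete}
\bigl\|V(\cdot,\delta)^{\frac1{p'}-\frac1q-\frac1r}\bigr\|_{L^r(\sigma)}\lesssim\bigl\|V_i^{\frac1{p'}-\frac1q}\bigr\|_{\ell^r}.
\end{equation}

Apply \eqref{E:thick} to $F(y)=\sum a_ie^{iz_i\cdot y}1_{S_i}(y)$, and send the $z_i$ far apart. Since $|\widehat{1_{S_i}}|\gtrsim|S_i|$ on a bounded set of measure comparable to $|S_i|^{-1}$,
$$
\bigl\|a_i(\delta V_i)^{1/q'}\bigr\|_{\ell^q}\lesssim\delta^{1/p'}\bigl\|a_i(\delta V_i)^{1/p}\bigr\|_{\ell^p}.
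$$
The norm of a diagonal map from $\ell^p$ to $\ell^q$ is the $\ell^r$ norm of its entries. Thus the right side of \eqref{E:discrete} is $O(\delta^{1/q})$, which is \eqref{E:cap}. \qed

\section{Upper bounds above cells}\label{S:cells}

For $g$ convex on $2Q$, define
$$
A_g(\xi,\delta):=|\{\xi'\in2Q:g(\xi')-g(\xi)-\nabla g(\xi)\cdot(\xi'-\xi)\leq\delta\}|.
$$
The set on the right is convex, and $A_g(\xi,C\delta)\leq C^2A_g(\xi,\delta)$ for $C\geq1$. This section is devoted to the following weighted local estimates.

\begin{proposition}\label{P:local}
Let $g$ range over a bounded set of convex functions in $C^\infty(2Q)$. For $R\geq2$ and $f$ supported in $Q$,
\begin{align}
\int_{B(0,R)}|\E_gf|^3&\lesssim R^\eps\int|f|^3J_g^{-1/2}\,d\xi,\label{E:local3}\\
\int_{B(0,R)}|\E_gf|^q&\lesssim R^\eps\int|f(\xi)|^q\sup_{R^{-20}\leq\delta\leq1}\frac{A_g(\xi,\delta)^{q-2}}\delta\,d\xi,\qquad3\leq q<\infty.\label{E:localq}
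\end{align}
\end{proposition}

We may assume that $R$ is large, and we may cut $f$ into $O(R^\eps)$ pieces. Both weights are bounded below, so any piece supported on a set of measure $O(R^{-2})$ is handled by H\"older's inequality. We call such sets negligible.

We will use cell decomposition and uniform finiteness for semialgebraic sets. We also use Kurdyka's theorem \cite{Kur}, in its version with parameters \cite{KP}: a semialgebraic set of bounded complexity is a union of $O(1)$ subsets, in each of which any two points $\xi,\xi'$ are joined by a curve of length $O(|\xi-\xi'|)$.

\subsection{Reduction to cells}

As in \cite{Li}, we first pass to polynomials. Cut $Q$ into squares $Q'$ of side about $R^{-\eps}$. A Taylor polynomial of degree $D=D(\eps)\geq2$ approximates $g$ to within $O(R^{-2})$ in $C^2(2Q')$. Let $g_R$ be this polynomial plus $R^{-1}|\xi|^2$. On $2Q'$ we have $|g_R-g|\lesssim R^{-1}$ and $D^2(g_R-g)\geq R^{-1}I$. The second property implies that $J_{g_R}\geq J_g$ and that the caps of $g_R$ in $2Q'$ lie inside those of $g$. Expanding $e^{it(g-g_R)}$ in a power series, we see that it suffices to treat $g_R$ on $Q'$. We rename it $g$, so that now $D^2g\geq R^{-1}I$.

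Let $P=L(Q)$ be a parallelogram, where $L$ is affine with Jacobian $|L|$. Suppose that $2P\subseteq2Q'$ and $|P|\geq R^{-2}$. Let $h:=\sup_{2Q}|D^2(g\circ L)|$, and let $g_P$ be $h^{-1}g\circ L$ minus its affine part at $0$. Then $g_P$ has bounded coefficients and is convex on $2Q$. Moreover,
$$
J_{g_P}=|L|^2h^{-2}J_g\circ L,\qquad|L|A_{g_P}(\xi,\delta)\leq A_g(L\xi,h\delta),
$$
with $R^{-3}\lesssim h\lesssim1$ and $J_{g_P}\gtrsim R^{-6}$. A change of variables gives
\begin{equation}\label{E:rescale}
\frac{\int_{\Pi_R}|\E_gf|^q}{\|f\|_q^q}=\frac{|L|^{q-2}}h\cdot\frac{\int_{\Pi_{hR}}|\E_{g_P}(f\circ L)|^q}{\|f\circ L\|_q^q}.
\end{equation}
Thus both weighted estimates pass from $g_P$ to $g$, provided that we prove them on slabs and use only heights $R^{-10}\lesssim\delta\lesssim1$.

Let $K_0$ be large, and let $Z:=\{\xi\in Q:|D^2g_P(\xi)|\leq1/K_0\}$. By Kurdyka's theorem, $Z$ is a union of $O_D(1)$ sets on each of which $\nabla g_P$ varies by $O_D(1/K_0)$. By convexity, each lies in a convex subset of $Q$ on which $g_P$ is within $O_D(1/K_0)$ of a tangent plane. Since $\sup_{2Q}|D^2g_P|=1$, the Remez inequality shows that this subset has area $O_D(K_0^{-1/D})$. Hence $Z$ is covered by $O_D(1)$ parallelograms of area $O_D(K_0^{-1/D})$. After subdividing them boundedly and discarding those that miss $Q$, their doubles lie in $2Q$.

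Starting from $P=Q'$, we set aside $P\setminus L(Z)$ and repeat this construction on the new parallelograms, until they become negligible. For large $K_0$ there are $O_D(\log R/\log K_0)$ generations, and so $O(R^\eps)$ parallelograms in all. Outside $Z$, one diagonal entry of $D^2g_P$ is $\gtrsim1/K_0$.

We may therefore assume that $g$ is a polynomial of degree at most $D$ with bounded coefficients, convex on $2Q$, and that $f$ is supported in a square $Q_0\subseteq\frac32Q$ on which $g_{22}\sim1$. We may take the side $c$ of $Q_0$ to be a small constant, chosen after the lower bound for $g_{22}$. Subscripts on $g$ denote partial derivatives.

On $Q_0$ we use the coordinates $y:=\xi_1$ and $s:=g_2(\xi)$, and we set $k:=g_{12}/g_{22}$ and $j:=J/g_{22}$. Then
\begin{equation}\label{E:forms}
dg_1=j\,dy+k\,ds,\qquad d\xi_2=g_{22}^{-1}ds-k\,dy.
\end{equation}
Since $J\geq0$ on $2Q$ and $J$ has bounded second derivatives, $|\nabla J|\lesssim J^{1/2}$ on $Q_0$. Hence
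\begin{equation}\label{E:Glaeser}
\partial_yk=\partial_sj=O(J^{1/2}),\qquad\partial_sk=O(1).
\end{equation}
For each dyadic $\lambda$ with $R^{-6}\lesssim\lambda\lesssim1$, the set $\{\xi\in Q_0:\lambda\leq J<2\lambda\}$ is, up to a null set, a union of $O(1)$ sets
\begin{equation}\label{E:cell}
E=\{s\in I,\ \psi(s)<y<\psi(s)+\beta(s)\}.
\end{equation}
Here $I$ is an open interval, and $\psi,\beta$ are $C^2$ semialgebraic functions of bounded complexity. Let $k_0(s)$ and $j_0(s)$ be the values of $k$ and $j$ at $y=\psi(s)$. The parts of $E$ where $\beta<R^{-2}$ or $|\psi'|>R^2$ are negligible. We cut the rest of $I$ into $O(\log^3R)$ intervals, on each of which:
\begin{itemize}
\item $\beta\sim b$ and $1+|\psi'|\sim\omega$, for some constants $b,\omega$;
\item $\psi'$ and $k_0'$ do not change sign;
\item either $|k_0'|\leq\lambda$, or $|k_0'|\sim\gamma$ for some constant $\lambda\leq\gamma\lesssim R^2$.
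\end{itemize}
We call the resulting sets \eqref{E:cell} \emph{cells}. On a cell, \eqref{E:forms} and \eqref{E:Glaeser} give $j_0\sim\lambda$ and
\begin{gather}
k=k_0(s)+O(\lambda^{1/2}b),\qquad|k_0'|\lesssim1+\lambda^{1/2}\omega,\label{E:k}\\
g_1=\int^s(k_0+j_0\psi')+O(\lambda b),\label{E:g1}
\end{gather}
for a suitable choice of primitive. Since $\psi$ is monotone, we also have
\begin{equation}\label{E:short}
\omega|I|+b\lesssim c.
\end{equation}

\subsection{Estimates on a cell}

We begin with the pieces on which the degenerate direction is essentially fixed.

\begin{lemma}\label{L:flat}
Let $E'$ be a semialgebraic subset of a cell, of bounded complexity, on which $k=\bar k+O(\lambda^{1/2})$ for a constant $\bar k$. Then $\int_{\Pi_R}|\E_gf|^3\lesssim R^\eps\lambda^{-1/2}\|f\|_3^3$ for $f$ supported in $E'$.
\end{lemma}

\begin{proof}
On $E'$,
$$
u^TD^2g\,u=ju_1^2+g_{22}(u_2+ku_1)^2\sim\lambda u_1^2+(u_2+\bar ku_1)^2.
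$$
In the coordinates $(\lambda^{1/2}\xi_1,\xi_2+\bar k\xi_1)$, the set $E'$ is therefore bounded, and the Hessian on it is comparable to the identity. By \eqref{E:rescale}, this change of variables costs the factor $\lambda^{-1/2}$.

Cut $E'$ into $R^{O(\eta)}$ semialgebraic sets of small diameter, on each of which the Hessian is constant to within $R^{-2\eta}$. After a further bounded affine change of variables, it equals $2I+O(R^{-2\eta})$ there. Now apply Kurdyka's theorem. Integrating the Hessian twice along the curves that it provides, we obtain the hypotheses of Lemma~\ref{L:jet} on each of the resulting sets. We conclude by taking $\eta$ small.
\end{proof}

\begin{lemma}\label{L:cell}
If $f$ is supported in a cell $E$, then
\begin{equation}\label{E:34}
\int_{\Pi_R}|\E_gf|^3\lesssim R^\eps\lambda^{-1/2}\|f\|_3^3,\qquad\int_{\Pi_R}|\E_gf|^4\lesssim R^\eps b^2\|f\|_4^4.
\end{equation}
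Moreover, $A_g(\xi,\lambda b^2)\gtrsim\lambda^{1/2}b^2$ for $\xi\in E$.
\end{lemma}

\begin{proof}
We apply the Bourgain--Guth decomposition \cite{BG} in the variable $s$. Let $K$ be a large integer. For a $K$-adic interval $\tau$, set $f_\tau:=f1_{\{s\in\tau\}}$ and $F_\tau:=\E_gf_\tau$. At a given point, either at most four children $\tau'$ of $\tau$ satisfy $|F_{\tau'}|\geq|F_\tau|/(2K)$, or three pairwise nonadjacent children $\tau_1,\tau_2,\tau_3$ do. Hence
$$
|F_\tau|\leq8\max_{\tau'}|F_{\tau'}|+2K\max_{\tau_1,\tau_2,\tau_3}|F_{\tau_1}F_{\tau_2}F_{\tau_3}|^{1/3}.
$$
Given $\ell_0\geq R^{-C}$, we iterate until the intervals have length at most $C_K\ell_0$, where $C_K$ is a large constant. If $K$ is large, the factors of $8$ accumulate to $O(R^\eps)$. Since $\|f_\tau\|_q^q$ is additive over each generation, it suffices to prove \eqref{E:34}, with $f_\tau$ on the right, for two kinds of functions on the left. These are $F_\tau$ with $|\tau|\leq C_K\ell_0$, and $|F_{\tau_1}F_{\tau_2}F_{\tau_3}|^{1/3}$ with $\ell:=|\tau|>C_K\ell_0$.

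\emph{The $L^3$ estimate.} If $|k_0'|\leq\lambda$, then Lemma~\ref{L:flat} applies to all of $E$, by \eqref{E:k}. Otherwise we take $\ell_0:=(\lambda/\gamma)^{1/2}$. By \eqref{E:k} and \eqref{E:short}, the variation of $k_0$ on an interval of length $O(\ell_0)$ is
$$
O(\min\{\gamma\ell_0,\ \ell_0+\lambda^{1/2}\})=O(\lambda^{1/2}).
$$
So Lemma~\ref{L:flat} handles the terms of the first kind.

By \eqref{E:g1} and \eqref{E:short}, $\nabla g=(\Gamma(s)+O(\lambda),s)$ on $E$, where $\Gamma'=k_0$ and $|\Gamma''|\sim\gamma$. For a term of the second kind, fix $s_0\in\tau\cap I$. We subtract a linear function from $g$ and change $\xi$ linearly, so that gradients are transformed by
$$
v\mapsto\Bigl(\frac{v_1-\Gamma(s_0)-\Gamma'(s_0)(v_2-s_0)}{C\gamma\ell^2},\ \frac{v_2-s_0}{C\ell}\Bigr).
$$
The new gradients lie in the unit ball, within $O(C_K^{-2})$ of three separated arcs of a curve with curvature comparable to $1$. The new frequencies are $O(R^C)$. Thus Lemma~\ref{L:tri} applies with $a\sim K^{-3}$. Undoing the change of variables and using H\"older's inequality,
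$$
\int_{\Pi_R}|F_{\tau_1}F_{\tau_2}F_{\tau_3}|\lesssim R^\eps(\gamma\ell^3)^{-\frac12}\|f_\tau\|_2^3\lesssim R^\eps(\gamma\ell^2)^{-\frac12}\|f_\tau\|_3^3\leq R^\eps\lambda^{-\frac12}\|f_\tau\|_3^3.
$$

\emph{The $L^4$ estimate.} We take $\ell_0:=\lambda^{1/2}b$. For a term of the first kind, $f_\tau$ is supported on a set of measure $O(\lambda^{1/2}b^2)$. By the $L^3$ estimate,
$$
\int_{\Pi_R}|F_\tau|^4\lesssim R^\eps\lambda^{-1/2}\|f_\tau\|_1\|f_\tau\|_3^3\lesssim R^\eps b^2\|f_\tau\|_4^4.
$$
For the second kind, we have $\|f_\tau\|_2^4\lesssim b\ell\|f_\tau\|_4^4$. By H\"older's inequality it therefore suffices to show, for nonadjacent children, that
\begin{equation}\label{E:bil}
\int|F_{\tau_1}F_{\tau_2}|^2\lesssim\frac b\ell\|f_{\tau_1}\|_2^2\|f_{\tau_2}\|_2^2.
\end{equation}
Parametrize $\xi\in E$ by $s$ and $z:=y-\psi(s)\in(0,Cb)$, so that $d\xi\sim dz\,ds$. Let $\xi'\in E$ have second coordinate $s'$, where $s\in\tau_1$ and $s'\in\tau_2$. For fixed $z$, the map
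$$
(s,\xi')\mapsto(g(\xi)+g(\xi'),\xi+\xi')
$$
has Jacobian $|\mathcal J|$, where $\mathcal J:=\partial_s\xi\cdot(\nabla g(\xi)-\nabla g(\xi'))$. By \eqref{E:forms},
$$
\mathcal J=\frac{s-s'}{g_{22}(\xi)}+\psi'(s)\bigl[g_1(\xi)-g_1(\xi')-k(\xi)(s-s')\bigr].
$$
Inserting \eqref{E:k} and \eqref{E:g1},
\begin{multline*}
\frac{\mathcal J}{s-s'}=\frac1{g_{22}(\xi)}+\frac{\psi'(s)}{s-s'}\int_{s'}^sj_0\psi'\\
+O\Bigl(\omega|s-s'|(1+\lambda^{\frac12}\omega)+\omega\lambda^{\frac12}b+\frac{\omega\lambda b}{|s-s'|}\Bigr).
\end{multline*}
Because $\psi'$ does not change sign, the first two terms on the right are nonnegative, and their sum is $\gtrsim1+\lambda\omega^2$. By \eqref{E:short} and $|s-s'|\geq\ell/K$, the error is $O((c+K/C_K)(1+\lambda^{1/2}\omega))$. These implicit constants do not depend on $c$, $K$, or $C_K$. Hence $|\mathcal J|\gtrsim\ell$ if $c$ is small and $C_K$ is large.

The map is semialgebraic of bounded complexity and its fibers are discrete, so they have $O(1)$ points. Integrating in $z$, the convolution of the measures $d\xi$ on the two pieces of the graph has density $O(b/\ell)$. Now \eqref{E:bil} follows from Plancherel's theorem and the Cauchy--Schwarz inequality.

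\emph{The caps.} Fix $\xi\in E$, and let $\Phi(\xi'):=g(\xi')-g(\xi)-\nabla g(\xi)\cdot(\xi'-\xi)$. Along the slice of $E$ on which $s'=s$, we have $d\Phi/dy'=g_1(\xi')-g_1(\xi)=O(\lambda b)$. So $\Phi\lesssim\lambda b^2$ at some point with $|\xi_1'-\xi_1|\gtrsim b$. Also $\Phi\lesssim\lambda b^2$ at $\xi+(0,\lambda^{1/2}b)$. These two points and $\xi$ span a triangle of area $\gtrsim\lambda^{1/2}b^2$, and $\Phi$ is convex.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:local}]
By our reductions, we may assume that $f$ is supported in a cell. The first inequality in \eqref{E:34} gives \eqref{E:local3}. For $3\leq q\leq4$, interpolation in \eqref{E:34} gives $\int_{\Pi_R}|\E_gf|^q\lesssim R^\eps W\|f\|_q^q$, where
$$
W=\lambda^{-\frac{4-q}2}b^{2(q-3)}=\frac{(\lambda^{1/2}b^2)^{q-2}}{\lambda b^2}\lesssim\frac{A_g(\xi,\lambda b^2)^{q-2}}{\lambda b^2},\qquad\xi\in E.
$$
Since $\lambda b^2\gtrsim R^{-10}$, this gives \eqref{E:localq}. For $q>4$, interpolation with $L^\infty$ gives the same bound with $W=1$, and $A_g(\xi,1)\gtrsim1$.
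\end{proof}

\section{Global estimates: The proofs of Theorems~\ref{T:surface} and~\ref{T:affine}}

After a finite decomposition and a similarity, we may assume that the relevant part of $\Sigma$ is the graph of a smooth convex function $g$ over $2Q$, and that $f$ is supported in $\frac12Q$. Then $A_g\lesssim V$.

\begin{proof}[Proof of Theorem~\ref{T:surface}]
We may assume that $\tilde q<\infty$. Suppose first that $p\geq q$. Since $V\sim\delta$ on some open set, \eqref{E:cap} forces $q\geq3$. Summing \eqref{E:cap} over dyadic $\delta$ shows that the weight in \eqref{E:localq} has $L^{r/q}$ norm $O(\log R)$. By H\"older's inequality,
$$
\|\E_gf\|_{L^q(B(0,R))}\lesssim R^\eps\|f\|_p
$$
for $f$ supported in $Q$. If $D^2g$ vanished to infinite order at some point, then for every $\eta>0$ we would have $V\gtrsim\delta^{2\eta}$ on a disc of radius $\delta^\eta$. This contradicts \eqref{E:cap}. By compactness, Lemma~\ref{L:eps} applies to $U=\frac12Q$ with some fixed $m$ and $\lambda$, and it gives the result.

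Suppose next that $p<q$, and let $h:=\frac q{p'}-1$. Then \eqref{E:cap} says that $h>0$ and $\sup_xV(x,\delta)^h\lesssim\delta$. This is also the cap condition at $(q_0,q_0)$, where $q_0:=h+2<q$. By the first case, the operator maps $L^{q_0}$ into $L^{q_1}$ for every $q_1>q_0$. The point $(\frac1p,\frac1q)$ lies on the segment from $(\frac1{q_0},\frac1{q_0})$ to $(1,0)$, so interpolation with the $L^1\to L^\infty$ bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:affine}]
Let $3<q<\infty$, and let $U:=\{\xi\in\frac12Q:\lambda\leq J<2\lambda\}$. Within a distance $c\lambda$ of a point of $U$, we have $J\gtrsim\lambda$, and $\partial_e^2g\gtrsim\lambda^{1/2}$ for some fixed $e$. By \eqref{E:local3}, Lemma~\ref{L:eps} applies with both exponents equal to $3$ and $B=\lambda^{-1/6}$. Thus
$$
\|\E_g(fJ^{1/4}1_U)\|_q\lesssim\lambda^{-\frac1{2q}-\eps}\|fJ^{1/4}1_U\|_3\lesssim\lambda^{\frac16-\frac1{2q}-\eps}\|f\|_{L^3(\mu)}.
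$$
Summing over dyadic $\lambda\lesssim1$,
\begin{equation}\label{E:uniform}
\|\widehat{f\mu}\|_q\lesssim\|f\|_{L^3(\mu)},\qquad q>3.
\end{equation}
H\"older's inequality and interpolation with the $L^1\to L^\infty$ bound give the stated range.
\end{proof}

We record that \eqref{E:uniform} holds uniformly over bounded sets of convex functions in $C^\infty(2Q)$.

\section{The scaling line: The proof of Theorem~\ref{T:line}}

We follow the bilinear-to-linear argument of Tao--Vargas--Vega \cite{TVV}, with Macbeath regions in place of their Whitney cubes. As in \cite{CS}, the bilinear estimate is obtained by interpolating linear bounds with a bilinear $L^2$ estimate.

In case (ii) we may assume that $J\not\equiv0$, and we let $\K$ be the epigraph of $g$. In case (i) we work in a chart, let $\K$ be the epigraph of $g$ over $2Q$, and assume that $f$ is supported in a sufficiently small neighborhood of the origin. It suffices to prove that
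\begin{equation}\label{E:rst}
\|\widehat{f\mu}\|_q^q\lesssim\mu(\Omega)^{q-2},\qquad|f|\leq1_\Omega,\quad3<q<4,
\end{equation}
for bounded subsets $\Omega$ of the graph. Indeed, $p<q$ on the line $q=2p'>3$, so real interpolation, together with the $L^1\to L^\infty$ bound, gives \eqref{E:affine} on that line. In case (i), H\"older's inequality gives the remaining exponents.

Choose a maximal family of interior points $y_i$ of $\K$ for which the sets $y_i+\frac15M_i$ are disjoint, where $M_i:=M_{y_i}$. The $M_i$ are bounded, since a convex function on $\R^2$ that is affine on a line has $J\equiv0$. By Lemma~\ref{L:Mac}, the sets $y_i+\frac12M_i$ cover the interior of $\K$. The same lemma shows that the sets $y_i+\frac78M_i$ through a given point have comparable shapes, and hence that they have bounded overlap. So there is a smooth partition of unity $\psi_i$, subordinate to the sets $y_i+\frac34M_i$, with $\|\widehat{\psi_i}\|_1\lesssim1$.

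Let $\nu$ be the image of $f\mu\otimes f\mu$ under $(x,x')\mapsto\frac{x+x'}2$, and let $G_i:=\widehat{\psi_i\nu}$. Since $J>0$ almost everywhere with respect to $\mu$, the measure $\nu$ is carried by the interior of $\K$. Thus $\widehat{f\mu}(z/2)^2=\sum_iG_i(z)$. Interpolating between the triangle inequality in $L^1$ and orthogonality in $L^2$, as in \cite[Lemma 6.1]{TVV},
\begin{equation}\label{E:Whitney}
\|\widehat{f\mu}\|_q^q\lesssim\sum_i\|G_i\|_{q/2}^{q/2}.
\end{equation}
If $y=\frac{x+x'}2\in y_i+M_i$, then $x-y\in M_y\subseteq2M_i$. Hence $G_i$ depends only on the restriction of $f$ to the part $\tau_i$ of the graph that lies in $y_i+3M_i$.

We normalize each $\tau_i$. Write $y_i=(g(\xi_i)+\delta_i,\xi_i)$. The projection of $M_i$ is $S(\xi_i,\delta_i)$, where
$$
S(\xi,\delta):=\{u:g(\xi+u)+g(\xi-u)-2g(\xi)\leq2\delta\}.
$$
Choose a linear map $L$ with $LB(0,1)\subseteq S(\xi_i,\delta_i)\subseteq LB(0,2)$, and set
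$$
\tilde g(u):=\delta_i^{-1}\bigl(g(\xi_i+Lu)-g(\xi_i)-\nabla g(\xi_i)\cdot Lu\bigr).
$$
Then $0\leq\tilde g\leq2$ on the unit disc. In case (ii), this bounds the coefficients of $\tilde g$ in terms of $D$. In case (i), only small $\delta_i$ occur, and $\|L\|\lesssim\delta_i^{1/m}$. So the derivatives of $\tilde g$ of order at least $m$ are bounded, and therefore so are the others. In both cases the functions $\tilde g$ form a bounded subset of $C^\infty(B(0,100))$.

In the new coordinates, $M_i$ is comparable to the unit ball and $\tau_i$ lies above $B(0,6)$. By concavity of the height above the graph, that height is at least $\frac14$ on the support of $\psi_i$.

\begin{lemma}\label{L:gain}
Let $3<q<4$. There exists $\vartheta>q-2$ such that, in the normalized coordinates, $\|G_i\|_{q/2}^{q/2}\lesssim\mu(\Omega\cap\tau_i)^\vartheta$.
\end{lemma}

\begin{proof}
We drop the tildes and assume that $\Omega\subseteq\tau_i$. Let $\alpha:=\mu(\Omega)\lesssim1$. By \eqref{E:uniform}, $\|G_i\|_{q_0/2}^{q_0/2}\lesssim\alpha^{q_0/3}$ for every $q_0>3$. By H\"older's inequality, with $q_0$ close to $3$, it suffices to show that $\|G_i\|_2^2\lesssim\alpha^{2+c}$ for some $c>0$.

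Let $\mathcal B(h,h')$ be $\psi_i$ times the image of $h\,d\xi\otimes h'\,d\xi'$ under the midpoint map. We must bound $\|\mathcal B(h,h)\|_2^2$ for $h=fJ^{1/4}$, and we have $\|h\|_2^2\lesssim\alpha$. The lower bound on the height implies that $|\nabla g(\xi)-\nabla g(\xi')|\gtrsim1$ for every contributing pair. The fibers of the midpoint map are the convex curves $\{\xi:g(\xi)+g(2\zeta-\xi)=\text{const}\}$, which have length $O(\rho)$ in any square of side $\rho$. By the coarea formula and the Cauchy--Schwarz inequality,
\begin{equation}\label{E:fiber}
\|\mathcal B(h',h'')\|_2^2\lesssim\min\{1,n\rho\}\|h'\|_2^2\|h''\|_2^2
\end{equation}
whenever $h'$ is supported in $n$ squares of side $\rho$. In particular, we may assume that $\alpha$ is small.

Let $a>0$ be small, and let $\rho:=\alpha^{1/4}$. We write $h=h_0+h_1+h_2$, where $h_0$ is the part on which $J\leq\alpha^a$. Thus $\|h_0\|_2^2\leq\alpha^{1+a/4}$. The rest of $\Omega$ lies above a set $\Omega'$ of area at most $\alpha^{1-a/4}$. Let $h_1$ be the part of $h1_{\Omega'}$ on those squares of a $\rho$-grid that meet $\Omega'$ in area at least $\alpha^{9/8}$. There are at most $\alpha^{-1/8-a/4}$ such squares. By \eqref{E:fiber}, every term involving $h_0$ or $h_1$ is $O(\alpha^{2+c})$. It remains to bound $\|\E_gh_2\|_4^4$. Let $\Omega_2\subseteq\Omega'$ be the set carrying $h_2$.

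We use the $L^{12/7}$ inequality of Moyua--Vargas--Vega \cite{MVV}; see also \cite[Section 2]{TVV}. If $\phi$ is sufficiently close to $|\xi|^2$ in $C^N(Q)$, with $N$ large, and $|h|\lesssim1_U$, then
$$
\|\E_\phi h\|_4^4\lesssim\sum_{\Delta\text{ dyadic square}}|\Delta|^{-1/3}|U\cap\Delta|^{7/3}.
$$
The set $\{J>\alpha^a\}$ is covered by $O(\alpha^{-Ca})$ discs, on each of which $g$ takes this form after an affine change of variables of distortion $O(\alpha^{-Ca})$. Here $C$ is absolute. Hence
$$
\|\E_gh_2\|_4^4\lesssim\alpha^{-Ca}|\Omega_2|\sum_{\ell\leq1\text{ dyadic}}\ell^{-2/3}\sup_\xi|\Omega_2\cap B(\xi,\ell)|^{4/3}.
$$
For $\ell\leq\rho$, we have $|\Omega_2\cap B(\xi,\ell)|\lesssim\min\{\ell^2,\alpha^{9/8}\}$, so these terms sum to $O(\alpha^{9/8})$. The others sum to $O(\rho^{-2/3}|\Omega_2|^{4/3})=O(\alpha^{7/6-a/3})$. Thus $\|\E_gh_2\|_4^4\lesssim\alpha^{2+1/8-Ca}$, which suffices for small $a$.
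\end{proof}

\begin{proof}[Proof of \eqref{E:rst}]
Let $w_i:=|M_i|^{1/2}$. An affine map of $\R^3$ multiplies $\mu$ by the square root of its Jacobian. Undoing the normalization therefore gives $\mu(\tau_i)\lesssim w_i$ and
\begin{equation}\label{E:Gi}
\|G_i\|_{q/2}^{q/2}\lesssim w_i^{q-2-\vartheta}\mu(\Omega\cap\tau_i)^\vartheta.
\end{equation}

We claim that, for each $w$, the sets $\tau_i$ with $w_i\sim w$ have bounded overlap. Let $x=(g(\xi),\xi)\in\tau_i$ and $e:=(1,0,0)$. In the normalized coordinates, $x+\delta_ie$ lies at a bounded distance from $y_i$ and at a distance $\gtrsim1$ from $\partial\K$. By Lemma~\ref{L:Mac}, $M_i$ is comparable to $M_{x+\delta_ie}$. Now $|M_{x+\delta e}|\sim\delta|S(\xi,\delta)|$, and $S(\xi,\delta)$ increases with $\delta$. So the $\delta_i$ with $x\in\tau_i$ and $w_i\sim w$ are mutually comparable. Since $\delta e\in M_{x+\delta e}$, Lemma~\ref{L:Mac} shows that the corresponding $M_i$ are mutually comparable too. The sets $y_i+\frac15M_i$ are disjoint and $y_i\in x+3M_i$, so the claim follows by comparing volumes.

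Combining the claim with \eqref{E:Whitney} and \eqref{E:Gi},
$$
\|\widehat{f\mu}\|_q^q\lesssim\sum_{w\text{ dyadic}}w^{q-2-\vartheta}\min\{w,\mu(\Omega)\}^{\vartheta-1}\mu(\Omega)\lesssim\mu(\Omega)^{q-2}.
$$
The series converges for small $w$ because $q>3$, and for large $w$ because $\vartheta>q-2$. In case (ii), every constant has depended only on $D$ and $q$.
\end{proof}

\end{document}
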